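\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,thmtools,thm-restate}
\usepackage{hyperref}
\declaretheorem[name=Theorem,numberwithin=section]{theorem}
\declaretheorem[name=Lemma,sibling=theorem]{lemma}
\declaretheorem[name=Proposition,sibling=theorem]{proposition}
\declaretheorem[name=Corollary,sibling=theorem]{corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\bot}
\newcommand{\ed}{\mathsf{ed}}
\newcommand{\tO}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\score}{\operatorname{score}}
\newcommand{\rt}{\mathrm{root}}
\newcommand{\dd}{\mathinner{.\,.}}

\title{Almost-Linear Approximation Scheme for Metric Edit Distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute a $(1+\eps)$-approximate alignment under arbitrary metric edit weights in randomized time
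\[
 N\cdot(\eps^{-1}\log\log N)^{O(\log N/\log\log N)},
\]
where $N$ is the total length of the two strings. This is $N^{1+o(1)}$ whenever $\eps\ge(\log N)^{-o(1)}$. The best factor previously known for metric weights in truly subquadratic time was $3$, and an almost-linear scheme was known only for estimating the unit-cost distance.

The algorithm uses only those metric axioms that involve the gap symbol. It therefore also handles arbitrary substitution costs with a uniform gap cost. Randomness is necessary: a deterministic algorithm needs $\Omega(N^2)$ queries to the metric for any constant factor below $3$.
\end{abstract}

\section{Introduction}

Let $X\in\Sigma^m$ be a \emph{source} string, let $Y\in\Sigma^n$ be a \emph{target} string, and put $N\coloneqq\max\{2,m+n\}$. An \emph{alignment} pairs some characters of $X$ with characters of $Y$ in order, deletes the rest of $X$, and inserts the rest of $Y$. A weight function $w$ on $\Sigma\cup\{\gap\}$ charges $w(a,b)$ for a pair, $w(a,\gap)$ for a deletion, and $w(\gap,b)$ for an insertion. The least total charge is the edit distance $\ed^w(X,Y)$. Dynamic programming finds it in $O(N^2)$ time~\cite{WF}. Even for unit costs, an exact $O(N^{2-\delta})$-time algorithm would refute the Strong Exponential Time Hypothesis~\cite{BI15}.

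For unit costs, Andoni, Krauthgamer, and Onak~\cite{AKO10} reached a polylogarithmic factor in $N^{1+\delta}$ time. Chakraborty, Das, Goldenberg, Kouck\'y, and Saks~\cite{CDGKS} reached a constant factor in truly subquadratic time. Later results include factor $3+\eps$ in $N^{1.6+o(1)}$ time~\cite{GRS20}, factor $O_\delta(1)$ in $N^{1+\delta}$ time~\cite{AN20}, and factor $3$ in $\tO(N^{11/6})$ time~\cite{Gor26}. Mao and Rubinstein~\cite{MR26} obtained factor $1+\eps$ in $N^2/2^{\log^{\Omega(1)}N}$ time. Recently, OpenAI~\cite{OAI26} gave a $(1+\eps)$-estimate in expected time $N^{1+o(1)}$ for each fixed $\eps$.

Much less is known when $w$ is an arbitrary metric. Kuszmaul~\cite{Kus19} gave factor $O(N^\delta)$ in $\tO(N^{2-\delta})$ time. Mader, Tavasoli, and Wang~\cite{MTW26} and Das, Kipouridis, and Kociumaka~\cite{DKK26} gave factor $3+\eps$ in $\tO_\eps(N^{7/4})$ and $\tO_\eps(N^{8/5})$ time, respectively. Gorbachev~\cite{Gor26} gave factor $3$ in $\tO(N^{40/21})$ time. If all nonzero costs are at least one and the distance is at most $k$, factor $1+\eps$ is possible in $\tO_\eps(N+k^2)$ time; see Wang~\cite{Wang26}, who also reports a concurrent result of Gorbachev. That bound is quadratic in the worst case.

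Gorbachev~\cite{Gor26} asked whether metric weights admit an approximation scheme with even a polylogarithmic saving over quadratic time, and whether they admit a constant factor in $N^{1+\delta}$ time. We give an approximation scheme in almost-linear time.

\subparagraph{Sketch of the unit-cost scheme.}
Our algorithm follows the architecture of~\cite{OAI26}. The source string is split by a tree, and each node keeps estimates of its distances to target substrings. Coarse estimates in the style of~\cite{AKO10} are improved over many rounds. A telescoping, cost-weighted variance shows that earlier estimates roughly predict the optimal alignment at most nodes; this develops an idea of~\cite{MR26}. Online learning controls the error left by the prediction. A node may inspect earlier rounds generously, because a chain of recursive calls can return to an earlier round only rarely. All of these ideas, including the separate treatment of nodes whose cost is almost entirely a length difference, appear in~\cite{OAI26}.

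\subparagraph{What we change.}
The scheme of~\cite{OAI26} indexes its estimates by target positions, prunes nodes by their length, and answers leaves by looking up equal symbols. Under general weights, length says nothing about cost, and a leaf can inspect only a few of its possible partners. We make three changes.

First, we index estimates by two real \emph{mass offsets}, the weighted analogue of diagonals from~\cite{MTW26,DKK26}. The size of a table then depends only on its additive precision. Second, we apply precision sampling to the \emph{decrease} of the children's estimates between consecutive rounds, and we control underestimates by one exponential moment. Third, we replace entropy-regularized optimization by Clarkson's reweighting~\cite{Cla95}, which bounds the number of rounds in which we miss the optimal choice. The resulting proof is self-contained and uses no result of~\cite{OAI26}.

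Below, \emph{with high probability} means with probability at least $1-N^{-c}$ for a constant $c$ of our choice.

\begin{restatable}[Metric weights]{theorem}{mainthm}\label{thm:main}
Given strings $X,Y$, a parameter $\eps\in(0,1)$, and constant-time oracle access to a metric $w$ on $\Sigma\cup\{\gap\}$, a randomized algorithm runs in time
\[
 N\cdot(\eps^{-1}\log\log N)^{O(\log N/\log\log N)}
\]
and returns an alignment that, with high probability, costs at most $(1+\eps)\,\ed^w(X,Y)$.
\end{restatable}

For fixed $\eps$, the time is $N^{1+O(\log\log\log N/\log\log N)}$. It does not depend on the alphabet or on the range of the weights. For unit costs, the theorem adds two things to~\cite{OAI26}: it returns an alignment, and it gives an explicit bound in which $\eps$ may decrease with $N$.

\subsection{Which Metric Axioms Are Needed?}

If $w$ is only symmetric, or only satisfies the triangle inequality, then any approximation takes $\Omega(N^2)$ queries~\cite{Gor26}. Nevertheless, we need only a small part of each assumption. Call $w$ \emph{gap-Lipschitz} if for all $a,b\in\Sigma$,
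\begin{equation}\label{eq:gl}
 g(a)\coloneqq w(a,\gap)=w(\gap,a)>0
 \qquad\text{and}\qquad |g(a)-g(b)|\le w(a,b).
\end{equation}
Every metric is gap-Lipschitz. So is every table of nonnegative substitution costs with a single positive gap cost.

\begin{restatable}[Gap-Lipschitz weights]{theorem}{glthm}\label{thm:gl}
Theorem~\ref{thm:main} holds for every gap-Lipschitz weight function.
\end{restatable}

\begin{restatable}[Further non-metric weights]{corollary}{nonmetriccor}\label{cor:nonmetric}
Let $w$ vanish exactly on equal arguments. Theorem~\ref{thm:main} holds in each of the following cases.
\begin{enumerate}
\item[(a)] $w$ satisfies the triangle inequality, and $w(a,b)\le\kappa\,w(b,a)$ for all $a,b\in\Sigma\cup\{\gap\}$ and a given $\kappa\ge1$. Here $\eps$ is replaced by $\eps/(\kappa+1)$ in the running time.
\item[(b)] $w$ is symmetric and $|\Sigma|=2$.
\end{enumerate}
\end{restatable}

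\subsection{Is Randomness Needed?}

A short adversary argument shows that factor three is a real barrier for deterministic algorithms.

\begin{restatable}[Deterministic lower bound]{theorem}{detthm}\label{thm:det}
Fix $\eta\in(0,2)$. A deterministic algorithm that returns a value in $[\ed^w(X,Y),(3-\eta)\ed^w(X,Y)]$ for every metric $w$ makes $\Omega(\eta^2N^2)$ oracle queries in the worst case, even if all weights lie in $\{0,1,2,3\}$.
\end{restatable}

\subsection{Open Questions}

The exponent $1$ in Theorem~\ref{thm:main} is optimal, but the result is asymptotic and leaves the following open.
\begin{enumerate}
\item \textbf{Lower-order terms.} Is $\tO_\eps(N)$ time possible? Is a polynomial dependence on $1/\eps$ possible? Our bound is no better than quadratic once $\eps$ falls below a small negative power of $\log N$.
\item \textbf{Arbitrary fixed weight tables.} The hard instances of~\cite{Gor26} use weights that grow with $N$. Does every fixed table admit an almost-linear scheme? Our prediction step needs~\eqref{eq:gl} without any constant-factor slack.
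\item \textbf{Deterministic algorithms.} Theorem~\ref{thm:det} does not exclude factor $3$ in truly subquadratic time, and it says nothing about unit costs.
\end{enumerate}

\subsection{Paper Organization}

Section~\ref{sec:prelim} sets up notation and basic tools. Section~\ref{sec:estimate} estimates the distance, and Section~\ref{sec:align} turns estimates into an alignment, proving Theorems~\ref{thm:main} and~\ref{thm:gl}. Section~\ref{sec:nonmetric} proves Corollary~\ref{cor:nonmetric}, and Section~\ref{sec:det} proves Theorem~\ref{thm:det}.

\section{Preliminaries}\label{sec:prelim}

Until Section~\ref{sec:nonmetric}, $w$ is gap-Lipschitz, $X$ is nonempty, and $d\coloneqq\ed^w(X,Y)$.

\subparagraph{Model and conventions.}
As in~\cite{DKK26}, we use a real RAM with arithmetic and comparisons but no rounding of reals. Logarithms are binary. Let $\ell$ be the least power of two that is at least $\log N$, and put
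\[
 L\coloneqq(\log\ell)^2,\qquad \Gamma\coloneqq(\eps^{-1}\log\ell)^{\ell/\log\ell}.
\]
Our target running time is $N\Gamma^{O(1)}$. The exact dynamic program meets it if $\eps<\ell^{-1/30}$ or if $N$ is below an absolute constant. We therefore assume that $\eps\ge\ell^{-1/30}$ and that $N$ is large. The notation $\tO$ hides powers of $\ell$. An event has \emph{overwhelming probability} if it fails with probability $2^{-\Omega(\ell^2)}$. This notion is preserved by intersections of $N^{O(1)}$ events.

\subparagraph{Masses and offsets.}
Strings are indexed from zero, and $S[i\dd j)$ consists of positions $i,\dots,j-1$. Put $\mu_S(i)\coloneqq\sum_{j<i}g(S[j])$. An alignment is a monotone path from $(0,0)$ to $(m,n)$ in the usual alignment graph. The \emph{offset} of vertex $(i,j)$ is $\mu_Y(j)-\mu_X(i)$. By~\eqref{eq:gl}, an edge changes the offset by at most its cost.

\begin{lemma}\label{lem:endpoint}
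Adding a character $b$ at either end of the target string changes the edit distance by at most $g(b)$ in absolute value.
\end{lemma}
\begin{proof}
Inserting $b$ costs $g(b)$. Conversely, remove $b$ from an alignment. If it was paired with $a$, delete $a$ instead. The cost grows by at most $g(a)-w(a,b)\le g(b)$.
\end{proof}

The next lemma makes the running time independent of the range of the weights. It rests on Kuszmaul's idea of discarding light characters~\cite{Kus19}; see also~\cite{DKK26}.

\begin{lemma}\label{lem:rough}
In $O(N\log N)$ time one can find $D$ with $d\le D\le2(N+2)^2d$.
\end{lemma}
\begin{proof}
Call a character \emph{$r$-heavy} if its gap cost exceeds $r$. Let $A(r)$ be the cost of the alignment that pairs the $r$-heavy characters of $X$ and $Y$ in order and leaves all others unpaired; put $A(r)=\infty$ if the counts differ. If no gap cost lies in $(r,r+d]$, an optimal alignment pairs every $r$-heavy character with another one. Hence in that case
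\begin{equation}\label{eq:heavy}
 A(r)\le d+Nr.
\end{equation}
To \emph{test} $r>0$, find $r'\in\{r,2r,\dots,(N+1)r\}$ with no gap cost in $(r',r'+r]$, and accept if $A(r')\le(N+2)^2r$. This takes linear time after sorting the gap costs. Acceptance implies $d\le(N+2)^2r$, and by~\eqref{eq:heavy} rejection implies $d>r$.

List zero and the distinct gap costs as $0=r_0<\dots<r_s$. Treat $r_0$ as rejected and $r_s$ as accepted. Binary search finds a rejected $r_j$ followed by an accepted $r_{j+1}$, so $r_j\le d\le(N+2)^2r_{j+1}$. Return $D\coloneqq\min\{A(r_j),(N+2)^2r_{j+1}\}$. If $d<r_{j+1}-r_j$, then~\eqref{eq:heavy} gives $A(r_j)\le(N+1)d$. Otherwise $r_{j+1}\le2d$.
\end{proof}

\subparagraph{Tables.}
We equip $\R^2$ with the $\ell_1$ norm and put $\Lambda\coloneqq1+1/\ell$. A \emph{table} is a finite set of points $p\in\R^2$ with real labels $\lambda(p)$. We identify it with the $\Lambda$-Lipschitz function
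\[
 F(q)\coloneqq\min_p\bigl(\lambda(p)+\Lambda\|q-p\|\bigr).
\]
If all labels dominate a $1$-Lipschitz function, then so does $F$. Evaluating $F$ amounts to four quadrant-minimum queries. For a table with $s\le N^{O(1)}$ points, range trees answer these in $\tO(1)$ time after $\tO(s)$ preprocessing.

\subparagraph{Precision sampling.}
We use the following form of precision sampling~\cite{AKO10}; the same estimator is used for the initial estimates in~\cite{OAI26}. For $\tau>0$ and $u\in(0,1]$, define
\[
 H_\tau(x,u)\coloneqq\begin{cases}\max\{x,\tau\}&\text{if }x\ge\tau u,\\0&\text{otherwise.}\end{cases}
\]
This function is nonnegative and nondecreasing in $x$.

\begin{lemma}\label{lem:sampling}
Let $0<\gamma\le1/4$ and $\tau=\gamma\theta$, and write $H=H_\tau$.
\begin{enumerate}
\item[(a)] For $x\ge0$, we have $H(x+\gamma\tau u,u)\le H(\frac{x}{1-\gamma},u)$ and $H(x-\gamma\tau u,u)\ge H(\frac{x}{1+\gamma},u)$.
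\item[(b)] Fix $x_1,\dots,x_B\ge0$, and let $u_1,\dots,u_B$ be independent and uniform in $\{1/B,2/B,\dots,1\}$. Then, for each $i$,
\[
 \E\exp\frac{H(x_i,u_i)-(1+\gamma)x_i}{\theta}\le1,
 \qquad\text{and}\qquad
 \E\exp\sum_{i=1}^B\frac{(1-\gamma)x_i-H(x_i,u_i)}{\theta}\le2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $H(x+\gamma\tau u,u)\ne0$, then $\tau u\le x/(1-\gamma)$, so $x+\gamma\tau u\le x/(1-\gamma)$. If $H(x/(1+\gamma),u)\ne0$, then $\tau u\le x/(1+\gamma)$, so $x-\gamma\tau u\ge x/(1+\gamma)$. Apply monotonicity.

(b) If $x_i\ge\tau$, then $H(x_i,u_i)=x_i$. Otherwise it is $\tau$ times a Bernoulli variable with mean $p\in[x_i/\tau-1/B,\,x_i/\tau]$. In that case
\[
 \E e^{H/\theta}\le e^{p\gamma(1+\gamma)}\le e^{(1+\gamma)x_i/\theta},\qquad
 \E e^{-H/\theta}\le e^{-p\gamma(1-\gamma)}\le e^{\gamma/B-(1-\gamma)x_i/\theta}.
\]
Multiply the second bound over $i$ and use $e^\gamma\le2$.
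\end{proof}

\section{Estimating the Distance}\label{sec:estimate}

\subsection{Proof Overview}

We split $X$ by an $M$-ary tree of height $h$, where $M$ is a small power of $\log N$. The cost of crossing a node is a Lipschitz function of the entry and exit offsets. Given a guess $k\approx d$, a table of \emph{scale} $\theta$ describes this function with about $k/\theta$ points and additive error about $\theta$.

A node must choose a \emph{route}, that is, an offset at each boundary between its children. In round $t$ it would like the route that minimizes the sum of the children's round-$t$ values. Reading these values precisely would shrink the scale by a polylogarithmic factor at every level, which is too expensive. Instead, the node reads the round-$(t-1)$ values precisely and estimates their decrease by sampling. Sampling shrinks the scale by only about $(\eps^{-1}\log\log N)^{O(1)}$ per level. It misses a small fraction $O(\gamma)$ of the decrease, but that fraction is recovered in the next round.

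Such a sample is reliable only for polylogarithmically many routes, chosen in advance. We choose them by reweighting, so that the optimal route beats all of them in only a few rounds. In those rounds we fall back on a predicted route, which is nearly optimal at most nodes. Summed over $T$ rounds, each level then loses only an $O(\gamma)$ fraction of its initial value. The average error per round is thus $O(\gamma h/T)$, which is small even though $T=o(h)$.

\subsection{From Alignments to Offsets}

Set
\begin{gather*}
 M\coloneqq\lceil\ell^{1/12}\rceil,\qquad h\coloneqq\lceil\log_MN\rceil,\qquad
 G\coloneqq\ell^2,\qquad R\coloneqq\ell^4,\qquad \xi\coloneqq 2G/R,\\
 \gamma\coloneqq\frac{\eps}{1000L^2},\qquad J\coloneqq M^{10},\qquad T\coloneqq\lceil h/L^2\rceil.
\end{gather*}
Then $h=\Theta(\ell/\log\ell)$, $J\le T$, and $\gamma\ge M^{-1/2}$. Note also that $e^{-L}=\ell^{-\omega(1)}$.

For $0\le i<m$ and real offsets $y,y'$, put $\zeta\coloneqq\mu_X(i)+y$ and $\zeta'\coloneqq\mu_X(i+1)+y'$, and define
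\[
 c_i(y,y')\coloneqq\min\Bigl\{g(X[i])+|\zeta-\zeta'|,\ \
 \min_{0\le j<n}\bigl(|\zeta-\mu_Y(j)|+w(X[i],Y[j])+|\mu_Y(j+1)-\zeta'|\bigr)\Bigr\}.
\]
The two options are to delete $X[i]$ and to pair it with $Y[j]$. For $m\le i<M^h$, put $c_i(y,y')\coloneqq|y-y'|$; we treat this as the deletion of a character of gap cost zero.

Build the complete $M$-ary tree with leaves $0,\dots,M^h-1$. For a node $v$ with leaves $l,\dots,r-1$, let
\[
 V_v(y,y')\coloneqq\min\Bigl\{\sum_{i=l}^{r-1}c_i(y_i,y_{i+1}) : y_l=y,\ y_r=y'\Bigr\}.
\]
The children of $v$ are $v_1,\dots,v_M$. For $a=(a_0,\dots,a_M)$, write $a^i\coloneqq(a_{i-1},a_i)$. By definition, $V_v(a_0,a_M)\le\sum_iV_{v_i}(a^i)$.

\begin{lemma}\label{lem:offsets}
Each $V_v$ is $1$-Lipschitz and satisfies $V_v(y,y')\ge|y-y'|$. Moreover, $V_\rt(q_\rt)=d$ for $q_\rt\coloneqq(0,\mu_Y(n)-\mu_X(m))$.
\end{lemma}
\begin{proof}
Each $c_i$ is a minimum of $1$-Lipschitz functions. For $i<m$ we have $y'-y=\zeta'-\zeta-g(X[i])$, so~\eqref{eq:gl} gives $c_i(y,y')\ge|y-y'|$. Both properties pass to $V_v$.

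Given an alignment, take the offset of its first vertex in each column $i<m$, and its final offset for $i\ge m$. This sequence shows $V_\rt(q_\rt)\le d$. Conversely, define $D_i\colon\R\to\R$ by $D_i(\mu_Y(j))=\ed^w(X[0\dd i),Y[0\dd j))$, extended linearly between these points and as a constant on each side. It is $1$-Lipschitz by Lemma~\ref{lem:endpoint}. We have $D_{i+1}\le D_i+g(X[i])$ and $D_{i+1}(\mu_Y(j+1))\le D_i(\mu_Y(j))+w(X[i],Y[j])$. Hence $D_{i+1}(\zeta')\le D_i(\zeta)+c_i(y,y')$. Summing over $i$, and using the Lipschitz property of $D_m$ for the padding, gives $d\le V_\rt(q_\rt)$.
\end{proof}

For the analysis, fix a minimizing sequence $f_0,\dots,f_{M^h}$ for $V_\rt(q_\rt)$. For a node $v$ with leaves $l,\dots,r-1$, put $q_v\coloneqq(f_l,f_r)$ and $d_v\coloneqq V_v(q_v)$. Then $d_v=\sum_id_{v_i}$. All of $f_l,\dots,f_r$ lie within $d_v$ of $f_l$, and in particular $|f_i|\le d$ for all $i$.

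Fix a guess $k>0$, and call it \emph{correct} if $d\le k\le2d$.

\subsection{Initial Estimates}

\begin{lemma}\label{lem:leaf}
For a leaf $v$ and $\theta\ge k/N^{O(1)}$, one can build a table $F\ge V_v$ in $\tO(1+k/\theta)$ time. If $k$ is correct, then $F(q_v)\le\Lambda d_v+8\theta$.
\end{lemma}
\begin{proof}
Let $i$ be the leaf. For each $y\in\theta\Z$ with $|y|\le2k+\theta$, add the point $(y,y-g(X[i]))$ with label $g(X[i])$. Unless the leaf is padding, also use binary search to find the $j$, if any, with $\mu_Y(j)\le\mu_X(i)+y<\mu_Y(j+1)$. Add the point $(\mu_Y(j)-\mu_X(i),\,\mu_Y(j+1)-\mu_X(i+1))$ with label $w(X[i],Y[j])$. Each label is the value of an option in $c_i$, so $F\ge V_v$.

Suppose that $c_i(q_v)$ is attained by pairing with a character $Y[j]$ of gap cost at least $\theta$. Then $|\mu_Y(j)-\mu_X(i)|\le|f_i|+d_v\le2k$, so $j$ is found and $F(q_v)\le\Lambda d_v$. In every other case, \eqref{eq:gl} shows that the deletion option costs at most $d_v+2\theta$. A grid point within $\theta$ of $f_i$ then gives $F(q_v)\le\Lambda(d_v+4\theta)$.
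\end{proof}

The next lemma adapts the tree distance of~\cite{AKO10} to offsets.

\begin{lemma}\label{lem:seed}
There is $\alpha=2^{O(L)}$ with the following property. For a node $v$ of height $j$ and $\theta\ge k/N^{O(1)}$, one can build a table $F$ in expected time $M^j(1+k/\theta)2^{O(h)}$ such that, with overwhelming probability, $F\ge V_v$ and, if $k$ is correct, $F(q_v)\le\alpha d_v+L\theta$.
\end{lemma}
\begin{proof}
For a leaf, use Lemma~\ref{lem:leaf}. Otherwise, let $c$ range over the descendants $\min\{j,\log\ell\}$ levels below $v$. There are $B'\le B\coloneqq M^{\log\ell}=2^{O(L)}$ of them. Put $\gamma_0\coloneqq1/\ell$ and $\tau\coloneqq\gamma_0\theta/G$. Draw independent uniform $u_c\in\{1/B',\dots,1\}$, and recursively build $F_c$ with parameter $\theta_c\coloneqq\gamma_0\tau u_c/L$. For each $y\in(\theta/B)\Z$ with $|y|\le k+\theta$, give $(y,y)$ the label
\[
 \frac1{1-\gamma_0}\Bigl(\theta+\sum_cH_\tau(F_c(y,y),u_c)\Bigr).
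\]
Apply Lemma~\ref{lem:sampling}(b) with $\gamma_0$ and $\theta/G$ in place of $\gamma$ and $\theta$. By Markov's inequality, fixed numbers $x_c\ge0$ satisfy, with overwhelming probability,
\begin{equation}\label{eq:seedconc}
 (1-\gamma_0)\sum_cx_c-\theta\le\sum_cH_\tau(x_c,u_c)\le(1+\gamma_0)\sum_cx_c+\theta.
\end{equation}
Take $x_c=V_c(y,y)$. If $F_c\ge V_c$ for all $c$, then the label is at least $\sum_cV_c(y,y)\ge V_v(y,y)$.

Now let $k$ be correct, and suppose $F_c(q_c)\le\alpha'd_c+L\theta_c$ for all $c$. Choose $y$ within $\theta/B$ of the first coordinate of $q_v$. Then $F_c(y,y)\le x_c+\gamma_0\tau u_c$ for the fixed numbers $x_c\coloneqq\alpha'd_c+4(d_v+\theta/B)$. By Lemma~\ref{lem:sampling}(a) and~\eqref{eq:seedconc} for $x_c/(1-\gamma_0)$, the label is at most $(1+4\gamma_0)((\alpha'+4B)d_v+6\theta)$. Thus
\[
 F(q_v)\le\bigl((1+4\gamma_0)(\alpha'+4B)+2\bigr)d_v+L\theta.
\]
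There are at most $h/\log\ell+1\le\ell$ recursion levels, so $\alpha=O(B\ell)$ suffices.

In each level the parameter shrinks by at most $B\ell^{O(1)}$. Hence there are $N^{O(1)}$ labels in total, and the union bound applies. In expectation, each level multiplies $1/\theta$ by only $\ell^{O(1)}$, since $\E[1/u_c]\le1+\ln B$. The product over all levels is $2^{O(h)}$. Finally, there are at most $2M^j$ calls, and a call with parameter $\theta'$ does $\tO(B^2(1+k/\theta'))$ work of its own.
\end{proof}

\subsection{Combining the Scales}

The algorithm has rounds $0,\dots,t_{\max}$, where
\[
 P\coloneqq\lceil\log\alpha\rceil+1,\qquad t_{\max}\coloneqq P(J+T)=O(h/L)\le\ell.
\]
The \emph{scales} of a node of depth $j$ are the numbers $2^ik$, $i\in\Z$, that lie in $[k/R^{2j+1},Nk]$. There are $O(\ell)$ of them, and all are at least $k/N^{O(1)}$.

We define a random table $F_t^\theta(v,\cdot)$ for every round $t$, node $v$, and scale $\theta$ of $v$. The algorithm will compute only some of these tables. Leaves use Lemma~\ref{lem:leaf} in all rounds. Internal nodes use Lemma~\ref{lem:seed} in round $0$ and the construction of Section~\ref{sec:round} afterwards. Call the table \emph{safe} if $F_t^\theta(v,\cdot)\ge V_v-G\theta$.

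Suppressing the arguments $(v,q)$, and letting $\theta,\theta',\beta$ denote scales of $v$, put
\begin{align*}
 U_t^\theta&\coloneqq\min\Bigl\{F_t^\theta,\ \min_{\theta'>\theta}\bigl(F_t^{\theta'}+G\theta'\bigr)\Bigr\},\\
 Z_t&\coloneqq\min_{s\le t}\ \max\Bigl\{V_v,\ \max_\theta\bigl(U_s^\theta-3L\theta\bigr)\Bigr\},\\
 \widehat Z_t^\beta&\coloneqq2G\beta+\min_{s\le t}\ \max_{\theta\ge\beta}\bigl(U_s^\theta-3L\theta\bigr).
\end{align*}
The function $Z_t$ is used only in the analysis. It is $\Lambda$-Lipschitz and satisfies $V_v\le Z_t\le Z_{t-1}$. Its computable substitute $\widehat Z_t^\beta$ involves only scales $\theta\ge\beta$.

\begin{lemma}\label{lem:scales}\leavevmode
\begin{enumerate}
\item[(a)] If the tables of $v$ up to round $t$ are safe, then $Z_t\le\widehat Z_t^\beta\le Z_t+2G\beta$.
\item[(b)] Let $x\ge d_v$ and $0\le z\le Nk$. If $F_t^\theta(v,q_v)\le x+3L\theta$ for all scales $\theta\ge z/(2R)$, then $Z_t(v,q_v)\le x+\xi z$.
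\end{enumerate}
\end{lemma}
\begin{proof}
(a) The upper bound is immediate. For the lower bound, $U_s^\theta\le U_s^\beta+G\beta$ for $\theta<\beta$ by definition, and $V_v\le U_s^\beta+G\beta$ by safety. Use $G+3L\le2G$.

(b) If a scale $\theta$ is below $z/(2R)$, there is a scale $\theta'\in[z/(2R),z/R]$. Then $U_t^\theta(v,q_v)\le x+(3L+G)\theta'\le x+\xi z$.
\end{proof}

The \emph{output} for the guess $k$ is $\widehat Z_{t_{\max}}^{k/R}(\rt,q_\rt)$.

\subsection{A Refinement Round}\label{sec:round}

Fix a round $t\ge1$ and an internal node $v$. Draw independent uniform $u_1,\dots,u_M\in\{1/M,\dots,1\}$. All scales of $v$ share these numbers in round $t$. Now fix a scale $\theta$, and put $\delta\coloneqq\theta/R$ and $\tau\coloneqq\gamma\theta$.

A \emph{state} is a point $(y,y')\in(\delta\Z)^2$ with $|y|\le k+\theta$ and $|y'-y|\le3R\theta$. Its \emph{routes} are the vectors $a\in(\delta\Z)^{M+1}$ with $a_0=y$, $a_M=y'$, and $|a_i-y|\le3R\theta$ for all $i$. A state has at most $(7R^2)^M$ routes.

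\subparagraph{Estimating a route.}
For $s<t$, abbreviate $\widehat Z_s(v_i,\cdot)\coloneqq\widehat Z_s^{\theta/R^2}(v_i,\cdot)$. If the earlier tables are safe, this function lies between $Z_s(v_i,\cdot)$ and $Z_s(v_i,\cdot)+\delta$. Let $\theta_i$ be the largest scale of $v_i$ with
\begin{equation}\label{eq:childscale}
 3L\theta_i\le\gamma\tau u_i.
\end{equation}
Then $\theta/R^2\le\gamma^2\theta u_i/(6L)\le\theta_i\le\theta/2$. For a route $a$, put $A_i\coloneqq\widehat Z_{t-1}(v_i,a^i)$ and
\begin{equation}\label{eq:Q}
 Q(a)\coloneqq\sum_{i=1}^M\Bigl(A_i-(1-2\gamma)\,H_\tau\bigl(A_i-U_t^{\theta_i}(v_i,a^i),\,u_i\bigr)\Bigr).
\end{equation}

\subparagraph{Scoring a route.}
Given functions $C_1,\dots,C_M$ on $\R^2$ and a vector $a\in\R^{M+1}$, write $\Delta_i\coloneqq a_i-a_{i-1}$, $\Delta\coloneqq a_M-a_0$, and $S(a)\coloneqq\sum_iC_i(a^i)$. Define
\[
 \score(a)\coloneqq S(a)+\sum_{i=1}^M\Bigl|\Delta_i-\frac{\Delta}{S(a)}\,C_i(a^i)\Bigr|,
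\]
where a quotient with denominator zero is read as zero. A low score means that $a$ is cheap and that its offset moves in proportion to its cost.

\subparagraph{Choosing the candidates.}
Each state $p$ has at most $2\ell^3$ \emph{candidates} among its routes, with ties broken lexicographically:
\begin{enumerate}
\item the \emph{greedy route}, which minimizes $\sum_i\widehat Z_{t-1}(v_i,a^i)$;
\item for each $s<t$, the \emph{$s$-predicted route}, which minimizes the score for $C_i=\widehat Z_s(v_i,\cdot)$;
\item $\ell^3$ routes drawn independently with probabilities proportional to their weights.
\end{enumerate}
A route \emph{wins} a round if its value $Q$ in that round is strictly less than the value of every candidate. Its \emph{weight} is $2^j$, where $j$ is the number of earlier rounds that it has won. Weights are kept separately for each triple $(v,\theta,p)$.

The table $F_t^\theta(v,\cdot)$ consists of all states $p$, with labels
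\[
 \lambda(p)\coloneqq L\theta+\min\{Q(a):a\text{ is a candidate of }p\}.
\]

\subsection{The Tables Are Safe}

\begin{lemma}\label{lem:safe}
For any guess $k$, the following hold with overwhelming probability. All tables are safe, and no route wins more than $O(M\log\ell)$ rounds.
\end{lemma}
\begin{proof}
Tables at leaves and in round $0$ are covered by Lemmas~\ref{lem:leaf} and~\ref{lem:seed}. Condition on all rounds before $t$, and assume that their tables are safe. Let $\mathcal E_v$ be the event that all round-$t$ tables in the subtree of $v$ are safe. We show by induction on the height of $v$ that, for all scales $\theta$ and points $q$,
\begin{equation}\label{eq:mgf}
 \E\Bigl[\ind_{\mathcal E_v}\exp\frac{V_v(q)-U_t^\theta(v,q)}{\theta}\Bigr]\le2.
\end{equation}
This is clear for leaves. For an internal node, put $\mathcal E\coloneqq\bigcap_i\mathcal E_{v_i}$ and $H\coloneqq H_\tau$.

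\subparagraph{One route.}
Fix a route $a$ of a state $p$. Let $x_i\coloneqq A_i-V_{v_i}(a^i)\ge0$ and $\psi_i\coloneqq V_{v_i}(a^i)-U_t^{\theta_i}(v_i,a^i)$. Then
\[
 V_v(p)-Q(a)\le\sum_i\bigl((1-2\gamma)H(x_i+\psi_i,u_i)-x_i\bigr).
\]
Put $x_i'\coloneqq x_i/(1-\gamma)$ and $B_i\coloneqq(\tau+\psi_i)\ind[\psi_i>\gamma\tau u_i]$. We have $H(x_i+\psi_i,u_i)\le H(x_i',u_i)+B_i$. For $\psi_i\le\gamma\tau u_i$, this is Lemma~\ref{lem:sampling}(a). Otherwise, the left side is at most $x_i+\psi_i\le H(x_i',u_i)+\psi_i$ if $x_i\ge\tau$, and at most $\tau+\psi_i$ if $x_i<\tau$. Since $(1-2\gamma)(1+\gamma)x_i'\le x_i$, we obtain
\begin{equation}\label{eq:split}
 V_v(p)-Q(a)\le\sum_i\Bigl((1-2\gamma)\bigl(H(x_i',u_i)-(1+\gamma)x_i'\bigr)+B_i\Bigr).
\end{equation}
If $B_i\ne0$, then $\psi_i>3L\theta_i$ by~\eqref{eq:childscale}, so $\psi_i/\theta\le\psi_i/\theta_i-3L/2$. The tables of $v_i$ do not depend on $u_i$. Hence~\eqref{eq:mgf} for $v_i$ gives
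\[
 \E\bigl[\ind_{\mathcal E_{v_i}}e^{B_i/\theta}\bigm|u_i\bigr]\le1+2e^{\gamma-3L/2}\le1+1/M.
\]
The rest of the $i$-th term of~\eqref{eq:split} depends only on $u_i$. Divided by $\theta$, it has exponential moment at most $1$, by Lemma~\ref{lem:sampling}(b) and Jensen's inequality. Different children use independent round-$t$ choices. Therefore
\[
 \E\bigl[\ind_{\mathcal E}\,e^{(V_v(p)-Q(a))/\theta}\bigr]\le(1+1/M)^M\le e.
\]

\subparagraph{The whole table.}
The candidates of $p$ are independent of the $u_i$ and of the round-$t$ choices below $v$. Summing over them yields
\begin{equation}\label{eq:label}
 \E\bigl[\ind_{\mathcal E}\,e^{(V_v(p)-\lambda(p))/\theta}\bigr]\le2\ell^3e^{1-L}.
\end{equation}
Because $V_v$ is $1$-Lipschitz and $\Lambda=1+1/\ell$,
\[
 V_v(q)-F_t^\theta(v,q)\le\max_p\bigl(V_v(p)-\lambda(p)-\|q-p\|/\ell\bigr).
\]
Two geometric series give $\sum_pe^{-\|q-p\|/(\ell\theta)}\le(4\ell R)^2$. Thus $\E[\ind_{\mathcal E}\exp((V_v(q)-F_t^\theta(v,q))/\theta)]\le\ell^{O(1)}e^{-L}\le1$. On $\mathcal E_v\subseteq\mathcal E$ we have $U_t^\theta\ge\min\{F_t^\theta,V_v\}$, and~\eqref{eq:mgf} follows.

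If some round-$t$ table is unsafe, consider a lowest node $v$ with such a table. There, $\mathcal E$ holds and some label satisfies $\lambda(p)<V_v(p)-G\theta$. By~\eqref{eq:label}, this has probability at most $e^{-G}$ for each of the $N^{O(1)}$ labels. A union bound over labels and rounds proves safety.

\subparagraph{Counting wins.}
Fix $(v,\theta,p)$ and a round. Condition on the weights and on the function $Q$, which is independent of this round's draws at $v$. Sort the routes by $Q$, and take the shortest prefix with more than a $1/\ell$ fraction of the total weight. The draws miss this prefix with probability at most $(1-1/\ell)^{\ell^3}\le e^{-\ell^2}$. If they hit it, the winners carry at most a $1/\ell$ fraction of the weight. So, with overwhelming probability, the total weight never exceeds $(1+1/\ell)^{t_{\max}}(7R^2)^M\le e(7R^2)^M$. A route with $j$ wins has weight $2^j$, and the bound follows.
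\end{proof}

\subsection{The Bound on the Approximation Factor}

Assume that $k$ is correct. Let $\mathcal G_t$ be the event that the conclusions of Lemmas~\ref{lem:seed} and~\ref{lem:safe} hold for rounds $0,\dots,t$. In this subsection, an inequality involving rounds up to $t$ is asserted on $\mathcal G_t$. Define
\[
 e_t(v)\coloneqq Z_t(v,q_v),\qquad E_t(v)\coloneqq\sum_ie_t(v_i),\qquad W_t\coloneqq\sum_{\text{all nodes }v}e_t(v).
\]
These quantities are nonincreasing in $t$. We have $d_v\le e_t(v)\le\alpha d_v$, and $e_t(v)\le\Lambda d_v$ at leaves. Consequently, $(h+1)d\le W_t\le\alpha(h+1)d$ and $d_v\le E_t(v)\le Nk$.

A \emph{path} of an internal node $v$ is a vector $a\in\R^{M+1}$ with $(a_0,a_M)=q_v$. The \emph{true path} $a^*$ lists the offsets $f_i$ at the boundaries of the children. Let $\nu_s(v)$ be the minimum of $\sum_iZ_s(v_i,a^i)$ over all paths, so that $d_v\le\nu_s(v)\le E_s(v)$.

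\begin{lemma}[The greedy route]\label{lem:greedy}
Let $t\ge1$ and $\nu\coloneqq\nu_{t-1}(v)$. For every scale $\theta\ge\nu/(2R)$, we have $F_t^\theta(v,q_v)\le\nu+2L\theta$. Consequently, $e_t(v)\le(1+\xi)\nu$.
\end{lemma}
\begin{proof}
Since $Z_{t-1}(v_i,(y,y'))\ge|y-y'|$, a minimizing path stays within $\nu\le2R\theta$ of its start. Rounding it to the nearest points of $\delta\Z$ gives a route of a state within distance $\delta$ of $q_v$. Because $H_\tau\ge0$, the greedy route of this state has $Q\le\nu+O(M\delta)$. This proves the first claim. The second follows from Lemma~\ref{lem:scales}(b) with $x=z=\nu$.
\end{proof}

\subparagraph{Predictions are accurate at most nodes.}
Fix a round $s$, and take scores with respect to $C_i=Z_s(v_i,\cdot)$. The \emph{irregularity} of a path $a$ is $\score(a)-\nu_s(v)$. It is the sum of two nonnegative terms: the excess $S(a)-\nu_s(v)$ and the deviation from proportional movement. Let $I_s(v)$ be the irregularity of the true path. The next two lemmas are our versions of the prediction step of~\cite{OAI26}.

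\begin{lemma}\label{lem:stable}
Let $a$ and $b$ be paths of irregularity at most $I$. If $|\Delta|\le(1-M^{-2})S(a)$, then $|a_j-b_j|\le8M^2I$ for all $j$.
\end{lemma}
\begin{proof}
Let $0<j<M$, and write $S_j(a)\coloneqq\sum_{i\le j}C_i(a^i)$. The path $(b_0,\dots,b_j,a_{j+1},\dots,a_M)$ costs at most $S_j(b)+\Lambda|a_j-b_j|+S(a)-S_j(a)$, and at least $\nu_s(v)\ge S(a)-I$. Together with the symmetric inequality, this gives
\[
 |S_j(a)-S_j(b)|\le\Lambda|a_j-b_j|+I.
\]
Put $\sigma_a\coloneqq\Delta/S(a)$ and $\sigma_b\coloneqq\Delta/S(b)$. Then $|a_j-a_0-\sigma_aS_j(a)|\le I$, and likewise for $b$. Also $|\sigma_a-\sigma_b|S_j(b)\le|S(a)-S(b)|\le I$. Hence
\[
 |a_j-b_j|\le|\sigma_a|\bigl(\Lambda|a_j-b_j|+I\bigr)+3I.
\]
The claim follows from $|\sigma_a|\Lambda\le1-M^{-2}/2$.
\end{proof}

\begin{lemma}\label{lem:regular}
On $\mathcal G_{t_0+J}$, some $s$ with $t_0\le s<t_0+J$ satisfies $\sum_vI_s(v)\le3W_{t_0}/M^5$, where the sum is over internal nodes.
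\end{lemma}
\begin{proof}
For $x\ge|\Delta|$, put $\varphi(x,\Delta)\coloneqq x+\Delta^2/(2x)$. Then $\varphi\le3x/2$, and $\partial\varphi/\partial x\in[1/2,1]$. Let $\varphi_s(v)\coloneqq\varphi(e_s(v),y'-y)$, where $q_v=(y,y')$, and let $\Phi_s$ be the sum of $\varphi_s(v)$ over all nodes.

Fix an internal node with $S\coloneqq E_s(v)>0$; if $S=0$, then $I_s(v)=0$ and all terms for this node vanish. Use the increments $\Delta_i,\Delta$ of the true path, and put $s_i\coloneqq e_s(v_i)$, $\sigma\coloneqq\Delta/S$, and $\nu\coloneqq\nu_s(v)$. We have
\begin{align*}
 \sum_i\varphi_s(v_i)-\varphi(S,\Delta)&=\sum_i\frac{(\Delta_i-\sigma s_i)^2}{2s_i}\ge\frac{(\sum_i|\Delta_i-\sigma s_i|)^2}{2S},\\
 \varphi(S,\Delta)-\varphi(\nu,\Delta)&\ge\frac{S-\nu}{2}\ge\frac{(S-\nu)^2}{2S},\\
 \varphi(\nu,\Delta)-\varphi_{s+1}(v)&\ge-\xi S.
\end{align*}
The first line uses Cauchy--Schwarz, and the last uses Lemma~\ref{lem:greedy}. Adding them gives
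\[
 \frac{I_s(v)^2}{4E_s(v)}\le\sum_i\varphi_s(v_i)-\varphi_{s+1}(v)+\xi E_s(v).
\]
Put $W\coloneqq W_{t_0}$ and sum over internal nodes. The leaves contribute at most $3d\le3W/h$ to $\Phi_{s+1}$, so the right sides sum to at most $\Phi_s-\Phi_{s+1}+3W/h+\xi W$. The average of this bound over the $J$ values of $s$ is at most $(3/(2J)+3/h+\xi)W\le2W/J$. Thus some $s$ has $\sum_vI_s(v)^2/E_s(v)\le8W/J$. Since $\sum_vE_s(v)\le W$, Cauchy--Schwarz gives $\sum_vI_s(v)\le W\sqrt{8/J}\le3W/M^5$.
\end{proof}

\subparagraph{One phase.}
We analyze the rounds in $P$ phases of $J+T$ rounds each. The first $J$ rounds of a phase supply a prediction, and the remaining $T$ rounds use it.

\begin{lemma}\label{lem:phase}
Let $t_1\coloneqq t_0+J$ and $t_2\coloneqq t_1+T$. There are random variables $\rho_v\ge0$, one for each internal node, such that on $\mathcal G_{t_2}$ every node $v$ satisfies
\[
 e_{t_2}(v)\le\Lambda d_v+\frac1T\sum_{v'\text{ internal in the subtree of }v}\rho_{v'}.
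\]
Conditioned on rounds $0,\dots,t_0$, they satisfy $\E[\ind_{\mathcal G_{t_2}}\sum_v\rho_v]\le6\gamma W_{t_0}$.
\end{lemma}
\begin{proof}
Condition on rounds $0,\dots,t_1$, assume $\mathcal G_{t_1}$, and fix $s$ as in Lemma~\ref{lem:regular}. For an internal node $v$, put
\[
 z_v\coloneqq E_{t_0}(v),\qquad \omega_v\coloneqq z_v/M^2+32M^3I_s(v).
\]
Then $\sum_vz_v\le W_{t_0}$ and $\sum_v\omega_v\le97W_{t_0}/M^2$.

Fix $v$. Call a scale $\theta$ \emph{relevant} if $z_v/(2R)\le\theta\le z_v$. There are $O(\log\ell)$ relevant scales. At such a scale, $d_v\le2R\theta$, so rounding $a^*$ to $\delta\Z$ gives a route $\hat a$ of a state $\hat q$ within distance $\delta$ of $q_v$. Let $b$ be the $s$-predicted route of $\hat q$. The conditioning fixes both routes, and $b$ is a candidate in every round after $t_1$. Fix $t$ with $t_1<t\le t_2$, and put
\[
 \overline E_t\coloneqq(1-4\gamma)E_t(v)+4\gamma E_{t-1}(v)\ge d_v.
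\]

\emph{Step 1: the estimates of $\hat a$ and $b$.}
Let $a\in\{\hat a,b\}$ and $x_i\coloneqq Z_{t-1}(v_i,a^i)-Z_t(v_i,a^i)\ge0$. If $x_i>0$, the minimum defining $Z_t(v_i,a^i)$ is attained in round $t$. Then $U_t^{\theta_i}(v_i,a^i)\le Z_t(v_i,a^i)+3L\theta_i$, and~\eqref{eq:childscale} gives $A_i-U_t^{\theta_i}(v_i,a^i)\ge x_i-\gamma\tau u_i$. By Lemma~\ref{lem:sampling}(a), the $i$-th value of $H_\tau$ in~\eqref{eq:Q} is at least $H_\tau(x_i/(1+\gamma),u_i)$. This also holds when $x_i=0$. Define
\[
 \Xi_a\coloneqq\frac1\theta\sum_i\Bigl(\frac{1-\gamma}{1+\gamma}\,x_i-H_\tau\Bigl(\frac{x_i}{1+\gamma},u_i\Bigr)\Bigr).
\]
The $x_i$ are independent of $u_1,\dots,u_M$, so $\E e^{\Xi_a}\le2$ by Lemma~\ref{lem:sampling}(b). This bound does not rely on $\mathcal G_t$. Since $(1-2\gamma)(1-\gamma)/(1+\gamma)\ge1-4\gamma$,
\begin{align}
 Q(a)&\le\sum_i\bigl((1-4\gamma)Z_t(v_i,a^i)+4\gamma Z_{t-1}(v_i,a^i)\bigr)+M\delta+\theta\max\{\Xi_a,0\}\notag\\
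 &\le\overline E_t+4\sum_{j=0}^M|a_j-a_j^*|+M\delta+L\theta+z_v\chi_t.\label{eq:Qupper}
\end{align}
Here $\chi_t$ is the sum of $\max\{\Xi_a-L,0\}$ over all relevant scales and both routes. It satisfies $\E\chi_t\le O(\log\ell)e^{-L}\le\xi$.

\emph{Step 2: the table of $v$.}
We claim that at every relevant scale,
\begin{equation}\label{eq:table}
 F_t^\theta(v,q_v)\le\overline E_t+\omega_v\ind[\hat a\text{ wins round }t]+z_v\chi_t+3L\theta.
\end{equation}
If $\hat a$ does not win, then $\lambda(\hat q)\le L\theta+Q(\hat a)$, and~\eqref{eq:Qupper} proves the claim. Suppose that $\hat a$ wins, and let $\Delta\coloneqq a_M^*-a_0^*$.

If $|\Delta|>(1-M^{-2})E_s(v)$, then $d_v\ge|\Delta|$ gives
\[
 \nu_{t-1}(v)\le E_s(v)\le d_v+z_v/M^2\le\overline E_t+\omega_v.
\]
Also $\nu_{t-1}(v)\le z_v$, so Lemma~\ref{lem:greedy} applies and proves the claim.

Otherwise we use $b$. Regard the score as a function of the $2M$ numbers $\Delta_i$ and $s_i\coloneqq C_i(a^i)$, on the domain $s_i\ge|\Delta_i|$. It is $3$-Lipschitz in the $\ell_1$ norm, because $|\Delta|\le S$ and $\sum_i|s_i/S-s_i'/S'|\le2\sum_i|s_i-s_i'|/S$. Let $b'$ be the path obtained from $b$ by moving its endpoints to $q_v$. Under $\widehat Z_s$, the score of $b$ is at most that of $\hat a$. Hence, under $Z_s$, the irregularity of $b'$ is at most $I_s(v)+O(M\delta)$. Lemma~\ref{lem:stable}, applied to $a^*$ and $b'$, yields
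\[
 4\sum_j|b_j-a_j^*|\le32M^3I_s(v)+O(M^4\delta)\le\omega_v+\theta.
\]
Now $\lambda(\hat q)\le L\theta+Q(b)$ and~\eqref{eq:Qupper} prove the claim.

\emph{Step 3: summing over rounds.}
At a scale $\theta>z_v$, Lemma~\ref{lem:greedy} gives $F_t^\theta(v,q_v)\le3L\theta$. Let $n_t$ be the number of relevant scales at which $\hat a$ wins round $t$. By~\eqref{eq:table} and Lemma~\ref{lem:scales}(b),
\[
 e_t(v)\le E_t(v)+4\gamma\bigl(E_{t-1}(v)-E_t(v)\bigr)+\omega_vn_t+z_v(\chi_t+\xi).
\]
Sum over $t_1<t\le t_2$. The second term telescopes, so
\[
 \sum_te_t(v)\le\sum_i\sum_te_t(v_i)+\rho_v,\qquad
 \rho_v\coloneqq4\gamma z_v+\omega_v\sum_tn_t+z_v\sum_t(\chi_t+\xi).
\]
Induction from the leaves gives $\sum_te_t(v)\le T\Lambda d_v+\sum_{v'}\rho_{v'}$. The left side is at least $Te_{t_2}(v)$, which proves the first assertion. On $\mathcal G_{t_2}$ we have $\sum_tn_t=O(M\log^2\ell)=O(ML)$ by Lemma~\ref{lem:safe}. Therefore
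\[
 \E\Bigl[\ind_{\mathcal G_{t_2}}\sum_v\rho_v\Bigr]\le\bigl(4\gamma+O(L/M)+2T\xi\bigr)W_{t_0}\le6\gamma W_{t_0}.\qedhere
\]
\end{proof}

\subparagraph{All phases together.}
Let $\overline W_p\coloneqq\E[\ind_{\mathcal G_t}W_t]$ for $t=p(J+T)$. Each $\rho_{v'}$ appears in the bounds of at most $h$ nodes, and $6\gamma h/T\le6\gamma L^2\le1/2$. Lemma~\ref{lem:phase} thus gives
\[
 \overline W_{p+1}\le\Lambda(h+1)d+\overline W_p/2.
\]
Since $\overline W_0\le\alpha(h+1)d$ and $2^{P-1}\ge\alpha$, we get $\overline W_{P-1}\le(2\Lambda+1)(h+1)d\le8hd$. Apply Lemma~\ref{lem:phase} to the root in the last phase:
\[
 \E\bigl[\ind_{\mathcal G_{t_{\max}}}(e_{t_{\max}}(\rt)-d)\bigr]\le d/\ell+48\gamma L^2d\le\eps d/20.
\]
The variable inside the expectation is nonnegative. By Markov's inequality, $e_{t_{\max}}(\rt)\le(1+\eps/2)d$ and $\mathcal G_{t_{\max}}$ both hold with probability at least $9/10-o(1)$. By Lemma~\ref{lem:scales}(a), the output is then at most $(1+\eps/2)d+\xi k\le(1+\eps)d$. For any guess, correct or not, the output is at least $d$ whenever all tables are safe.

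\subsection{Running Time and the Resulting Estimate}

A \emph{request} $(v,t,\theta)$ computes the tables of $v$ for all rounds up to $t$ and all scales at least $\theta$. The output needs only the request $(\rt,t_{\max},k/R)$. Random choices are stored when first made, so overlapping requests agree.

If $v$ is internal and $t\ge1$, the request is served after two requests to each child:
\[
 (v_i,\,t,\,\theta_i)\qquad\text{and}\qquad(v_i,\,t-1,\,\theta/R^2).
\]
The first supplies the round-$t$ values in~\eqref{eq:Q} for all scales at least $\theta$, because $\theta_i$ is nondecreasing in $\theta$. The second supplies every $\widehat Z_s$. It also supplies all values needed for the earlier rounds of $v$, and hence for the weights.

All requests have $\theta\le k$. Each scale $\theta'\ge\theta$ has $\tO(k/\theta)$ states. We enumerate all $(7R^2)^M=2^{O(h)}$ routes of each state, spending $\tO(1)$ time per route and round. Including round $0$, a request at height $j$ therefore does $M^j2^{O(h)}k/\theta$ expected work of its own.

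Let $\mathcal T(j,t)$ be the largest expected time of a request at height $j$ and round $t$, divided by $k/\theta$, when repeated subrequests are charged in full. The number $u_i$ is independent of all choices in the subtree of $v_i$, and
\[
 \E[\theta/\theta_i]\le K\coloneqq6L(1+\ln M)/\gamma^2=(\eps^{-1}\log\ell)^{O(1)}.
\]
It follows that
\[
 \mathcal T(j,t)\le M^j2^{O(h)}+MK\,\mathcal T(j-1,t)+MR^2\,\mathcal T(j-1,t-1),
\]
where the last two terms are absent if $j=0$ or $t=0$. Unrolling produces fewer than $2^{h+1}$ terms. Each contains at most $h$ factors $K$ and at most $t_{\max}$ factors $R^2$. Since $t_{\max}=O(h/L)$, we have $R^{2t_{\max}}=2^{O(h)}$. With $M^h\le MN$, the expected time for one guess is at most
\[
 R\cdot M^h2^{O(h)}K^h=N\Gamma^{O(1)}.
\]

\begin{proposition}\label{prop:estimate}
In worst-case time $N\Gamma^{O(1)}$, one can compute a number that lies in $[d,(1+\eps)d]$ with probability at least $2/3$.
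\end{proposition}
\begin{proof}
Compute $D$ by Lemma~\ref{lem:rough}, and return $0$ if $D=0$. Otherwise, one of the $O(\log N)$ guesses $k=D/2^i$ with $0\le i\le\log(2(N+2)^2)$ is correct. Run the algorithm for each guess, stopping it after ten times the bound on its expected time. Return the minimum of $D$ and all outputs. With overwhelming probability, no output is below $d$. With probability at least $4/5-o(1)$, the run for a correct guess finishes and outputs at most $(1+\eps)d$.
\end{proof}

\section{Recovering an Alignment}\label{sec:align}

We use the estimator as a black box in a shallow recursion, in the spirit of Charikar, Geri, Kim, and Kuszmaul~\cite{CGKK18}. Put
\[
 B\coloneqq2^{\lceil\ell/\log\ell\rceil},\qquad r\coloneqq\log\ell,\qquad\eps'\coloneqq\eps/(12r).
\]
Each estimate below is the median of $O(\log N)$ runs of Proposition~\ref{prop:estimate} with accuracy $\eps'$. We make $N^{O(1)}$ estimates, so with high probability all of them are correct. Since $\ell/\log\ell$ is nondecreasing, an estimate for strings of total length $N'\le N$ takes $N'\Gamma^{O(1)}$ time.

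Consider a subproblem $(X',Y')$ of distance $d'$. If $|X'|=1$, solve it exactly in linear time. Otherwise compute an estimate $D\in[d',2d']$. If $D=0$, no gap can be used, so pair the characters in order. Assume $D>0$. Split $X'$ into at most $B$ nonempty pieces of length at most $\lceil|X'|/B\rceil$, and put $\delta\coloneqq\eps'D/B$.

Scan the boundaries of $Y'$ from left to right. \emph{Mark} boundary $0$, and mark each boundary whose prefix mass exceeds that of the last marked one by at least $\delta$. At an interior cut $x$ of $X'$, \emph{allow} the marked boundaries $p$ with $|\mu_{Y'}(p)-\mu_{X'}(x)|\le D+\delta$. There are $O(B/\eps')$ of them. At the first and last cuts, allow only $0$ and $|Y'|$, respectively.

Estimate the distance from each piece to each substring of $Y'$ whose endpoints are allowed at the two cuts of that piece. By dynamic programming, choose a nondecreasing sequence of allowed boundaries that minimizes the sum of the estimates. Recurse on the resulting pairs and concatenate their alignments.

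\subparagraph{The cost of the alignment.}
Split an optimal alignment at the cuts. Its offsets there are at most $D$ in absolute value. Move each interior target boundary back to the nearest marked one. This preserves their order, produces allowed boundaries, and moves each by less than $\delta$ in mass. By Lemma~\ref{lem:endpoint}, the distances of the resulting pairs sum to at most $d'+2B\delta\le(1+4\eps')d'$. Hence the true distances of the chosen pairs sum to at most
\[
 (1+\eps')(1+4\eps')d'\le(1+6\eps')d'.
\]
The recursion has depth at most $r$, because $B^r\ge N$. The final alignment therefore costs at most $(1+6\eps')^rd\le e^{\eps/2}d\le(1+\eps)d$.

\subparagraph{Running time.}
Each subproblem makes $O(B^3/\eps'^2)=\Gamma^{O(1)}$ estimates on its own substrings. The subproblems at one depth have total length at most $N$. The total time is thus $N\Gamma^{O(1)}$, and both main theorems follow.

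\mainthm*
\glthm*

\section{Non-Metric Weight Functions}\label{sec:nonmetric}

\nonmetriccor*

\begin{proof}
(a) Put $\pi(a)\coloneqq(w(\gap,a)-w(a,\gap))/2$, so that $\pi(\gap)=0$, and define
\[
 w'(a,b)\coloneqq w(a,b)+\pi(a)-\pi(b).
\]
The $w'$-cost of an alignment differs from its $w$-cost by a number that depends only on $X$ and $Y$. Under $w'$, inserting and deleting $a$ both cost $g'(a)\coloneqq(w(\gap,a)+w(a,\gap))/2>0$. The inequality $|g'(a)-g'(b)|\le w'(a,b)$ is equivalent to the two triangle inequalities
\[
 w(a,\gap)\le w(a,b)+w(b,\gap),\qquad w(\gap,b)\le w(\gap,a)+w(a,b).
\]
Hence $w'$ is gap-Lipschitz. The triangle inequality also gives $\pi(a)-\pi(b)\le w(b,a)\le\kappa\,w(a,b)$, so $\ed^{w'}\le(\kappa+1)\ed^w$. Apply Theorem~\ref{thm:gl} to $w'$ with accuracy $\eps/(\kappa+1)$. The returned alignment exceeds the optimum by at most $\eps\,\ed^w(X,Y)$, and this excess is the same under $w$ and $w'$.

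(b) Let $w'$ be the shortest-path metric induced by $w$ on $\Sigma\cup\{\gap\}$. Gorbachev~\cite[Section~5.3]{Gor26} proves that $\ed^w(X,Y)=\ed^{w'}(X,Y)+C$ for some $C\ge0$, and that an alignment of $w'$-cost $c$ can be converted in linear time into one of $w$-cost at most $c+C$. Apply Theorem~\ref{thm:main} to $w'$ and convert the result.
\end{proof}

\section{A Lower Bound for Deterministic Algorithms}\label{sec:det}

Like the oracle lower bound of~\cite{Gor26}, the argument hides a cheap alignment in weights that the algorithm has not read.

\detthm*

\begin{proof}
Let $X=a_0\cdots a_{n-1}$ and $Y=b_0\cdots b_{n-1}$ consist of $2n$ distinct symbols. All gap costs are $2$, distinct symbols of the same string are at distance $2$, and $w(a_i,b_j)=w(b_j,a_i)\in\{1,3\}$. Every such choice is a metric, because two distinct symbols joined by two edges of length $1$ belong to the same string.

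Run the algorithm with all $w(a_i,b_j)=3$. The distance is $3n$, so the answer is at least $3n$. Put $s\coloneqq\lfloor\eta n/20\rfloor$, and suppose that fewer than $s^2$ queries were made. Then for some shift $j\in\{0,\dots,s-1\}$, fewer than $s$ of the pairs $\{a_i,b_{i+j}\}$ were queried. Lower the weights of the unqueried pairs of this shift to $1$. The answer does not change, but the distance is now at most $n+2s+4s$. Since
\[
 (3-\eta)(n+6s)\le3n-\eta n+18s<3n,
\]
the answer is too large. Hence at least $s^2=\Omega(\eta^2N^2)$ queries are needed.
\end{proof}

\end{document}
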